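\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\Torus}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\grad}{\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Global stability of the 3D Couette flow with large streaks\\ and waves of size $\mathbf{Re}^{-2/3}$}
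\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 3D Navier--Stokes equations near the Couette flow on $\Torus\times\Real\times\Torus$ at small viscosity $\nu$. The known global stability theorems require a perturbation of size at most $c_0\nu$ with $c_0$ small. We prove global stability for Sobolev perturbations of size $K\nu^{2/3}$ whose streamwise-averaged cross-flow has size $K\nu$, where $K$ is arbitrary. The only further hypothesis is that an explicit limiting streak never has a growing Rayleigh mode. This hypothesis is not needed when $K$ is small, and it holds for some streaks of arbitrarily large amplitude. Both exponents are optimal for staying close to the Couette flow, and the normal velocity is damped at the full linear rate $t^{-2}$. We also disprove the natural converse: for an open set of data the limiting streak is linearly unstable during a time of order $\nu^{-1}$, and yet the solution returns to the Couette flow.
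\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
Let $(y,0,0)+u$ solve the incompressible Navier--Stokes equations with viscosity $\nu=\mathbf{Re}^{-1}$ for $(x,y,z)\in\Torus\times\Real\times\Torus$, where $\Torus=\Real/2\pi\mathbb Z$. Then
\begin{equation}\label{NS}
\partial_tu+y\partial_xu+u^2e_1+u\cdot\grad u+\grad p=\nu\Delta u,\qquad \dv u=0,\qquad u(0)=u_{in}.
\end{equation}
Write $f_0$ for the $x$-average of $f$ and $f_{\neq}=f-f_0$. We call $u_0^1$ the \emph{streak}, $\bar u=(u_0^2,u_0^3)$ the \emph{roll}, and $u_{\neq}$ the \emph{waves}. Our aim is to describe the solution for all time when the waves are much larger than $\nu$ and the streak they help to produce is not small.

\subsection{History and context of new results}
A roll of size $\nu$ creates a streak of size one by the lift-up effect. In the physical literature, transition thresholds are estimated by asking when this streak becomes linearly unstable. The roll is either present initially or generated by oblique waves; see Reddy, Schmid, Baggett and Henningson \cite{RSBH} and Chapman \cite{Ch}.

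Bedrossian, Germain and Masmoudi \cite{BGM1} proved that Gevrey data of size $\epsilon\le c_0\nu$, with $c_0$ small, give global solutions which return to the Couette flow. They bound $u^1_{\neq}$ and $u^2_{\neq}$ by $\epsilon\jap t^{\delta_1}$ and $\epsilon\jap t^{-2+\delta_1}$ times an enhanced dissipation factor, for any $\delta_1>0$. In Sobolev spaces they obtained the threshold $\nu^{3/2}$ \cite{BGM3}, which Wei and Zhang \cite{WZ} improved to $c_0\nu$ in $H^2$. The threshold $c_0\nu$ is also known between walls \cite{CWZ} and, under a low frequency condition, on $\Torus\times\Real^2$ \cite{CYY}. In all of these works the whole perturbation is $O(\nu)$ and the streak stays small. For Gevrey data of size $\epsilon\le\nu^{2/3+\delta}$, the paper \cite{BGM2} follows the solution up to the finite time $c_0\epsilon^{-1}$, again while the streak is small. The exponent $2/3$ first appeared there.

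Theorem \ref{thm:main} extends the global result of \cite{BGM1} in three ways. The waves may have size $\nu^{2/3}$ instead of $\nu$. The small constant is replaced by an arbitrary one, under an inviscid spectral condition. Finally, the loss $\delta_1$ is removed.

\subsection{Linearized equations}
Set $U(t,X,y,z)=u(t,X+ty,y,z)$, $\grad_L=(\partial_X,\partial_y-t\partial_X,\partial_z)$ and $\cN=U\cdot\grad_LU$. For a frequency $\xi=(k,\eta,l)$ put
\[
\xi_t=(k,\eta_t,l),\qquad \eta_t=\eta-kt,\qquad \rho=|\xi_t|,\qquad h=|(k,l)|.
\]
When $h\ne0$, the plane $\xi_t^\perp$ has the Craya--Herring orthonormal basis \cite{He}
\[
\mathbf a=\frac{(-k\eta_t,\,h^2,\,-l\eta_t)}{h\rho},\qquad \mathbf b=\frac{(l,0,-k)}{h}.
\]
Write $\widehat U=\alpha\mathbf a+\beta\mathbf b$. The equations for $\Delta u^2$ and for the normal vorticity become
\begin{equation}\label{ab}
(\partial_t+\nu\rho^2)(\rho\alpha)=-\rho\,\mathbf a\cdot\widehat\cN,\qquad
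(\partial_t+\nu\rho^2)\beta=-\frac lh\widehat U^2-\mathbf b\cdot\widehat\cN,\qquad \widehat U^2=\frac h\rho\alpha.
\end{equation}
For $k\neq0$ we have $\jap t/|\xi|\lesssim\rho\lesssim|\xi|\jap t$. Integrating \eqref{ab} with $\cN=0$ therefore gives
\begin{equation}\label{lin}
|\widehat U(t,\xi)|\lesssim|\xi|^4e^{-\nu\int_{t'}^t\rho^2}|\widehat U(t',\xi)|,\qquad 0\le t'\le t,\quad k\ne0.
\end{equation}
If also $\nu=0$, then $\rho^2\widehat U^2$ is constant and $\partial_t\widehat U^3=2kl\rho^{-2}\widehat U^2$. So $U^2_{\neq}$ decays like $t^{-2}$, while $U^3_{\neq}$ tends to $u^3_\infty=\sum_{k\neq0}u^3_{\infty,k}(y,z)e^{ikX}$, where
\[
\widehat{u^3_\infty}=\widehat{u^3_{in}}+2kl|\xi|^2\,\widehat{u^2_{in}}\int_0^\infty\rho^{-4}\,dt\qquad(k\ne0).
\]

\subsection{Streaks}
In the slow time $\tau=\nu t$, an $x$-independent solution $u=(S,\nu R)$, with $R=(R^2,R^3)$, satisfies a system on $\Real\times\Torus$ which does not contain $\nu$:
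\begin{equation}\label{streak}
\partial_\tau S+R\cdot\grad S+R^2=\Delta S,\qquad \partial_\tau R+\PP(R\cdot\grad R)=\Delta R,\qquad \dv R=0.
\end{equation}
Here $\PP$ is the Leray projection in $(y,z)$. For divergence-free $r\in H^m(\Real\times\Torus)$ we denote by $Y_r=(S_r,R_r)$ the solution with data $(0,r)$. It is global and tends to zero (Lemma \ref{lem:streak}).

\begin{definition}
A streak $S$ is \emph{Rayleigh unstable} if there are an integer $k\ge1$, a number $c$ with $\im c>0$, and $0\ne p\in H^2(\Real\times\Torus)$ such that
\begin{equation}\label{Ray}
(V-c)(\Delta-k^2)p=2\grad V\cdot\grad p,\qquad V=y+S(y,z).
\end{equation}
A roll $r$ is \emph{spectrally stable} if $S_r(\tau)$ is Rayleigh unstable for no $\tau\ge0$.
\end{definition}

This is the classical equation for growing Euler modes of the flow $(V,0,0)$; see \cite{Ho}. The roll that matters includes the one which the waves generate before they are dissipated. We define the \emph{effective roll} of $u_{in}$ by
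\begin{equation}\label{eff}
r[u_{in}]=\nu^{-1}\bar u_{in}-\nu^{-4/3}\big(\tfrac32\big)^{1/3}\Gamma\big(\tfrac43\big)\;\PP\Big(0,\ \partial_z\sum_{k\ne0}|k|^{-2/3}|u^3_{\infty,k}|^2\Big).
\end{equation}

\subsection{Statement of results}

\begin{theorem}\label{thm:main}
For each integer $m\ge30$ there is an integer $N=N(m)$ with the following property. Let $r_*\in H^m$ be spectrally stable and let $K\ge1$. There are $\delta_0,c>0$, depending only on $m$ and $r_*$, and $\nu_0=\nu_0(m,r_*,K)>0$ such that the following holds. Suppose that $\nu\le\nu_0$, that $u_{in}$ is divergence-free with
\begin{equation}\label{size}
\epsilon:=\norm{u_{in}}_{H^N}\le K\nu^{2/3},\qquad \norm{\bar u_{in}}_{H^N}\le K\nu,
\end{equation}
and that $r=r[u_{in}]$ satisfies $\norm{r-r_*}_{H^m}\le\delta_0$. Then the solution of \eqref{NS} is global, and with constants independent of $\nu,\epsilon,t$ we have:
\begin{itemize}
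\item[(i)] approximation by the limiting streak,
\[
\norm{u_0^1(t)-S_r(\nu t)}_{H^m}\lesssim\nu^{1/4}\quad(t\ge0),\qquad
\norm{\nu^{-1}\bar u(t)-R_r(\nu t)}_{H^m}\lesssim\nu^{1/4}\quad(t\ge\nu^{-1/3}|\log\nu|);
\]
\item[(ii)] return to the Couette flow,
\[
\norm{u_0^1(t)}_{H^m}+\nu^{-1}\norm{\bar u(t)}_{H^m}\lesssim1,\qquad\lim_{t\to\infty}\norm{u(t)}_{H^m}=0;
\]
\item[(iii)] inviscid damping and enhanced dissipation,
\[
\norm{U_{\neq}(t)}_{H^m}+\jap t^2\norm{U^2_{\neq}(t)}_{H^m}\lesssim\epsilon\,e^{-\nu^{1/3}t/4}\quad(t\ge0),\qquad
\norm{u_{\neq}(t)}_{H^m}\lesssim\epsilon\,e^{-c/\nu}\quad(t\ge\nu^{-1}).
\]
\end{itemize}
\end{theorem}

\begin{remark}
Only growing modes are excluded. The profiles $y+S_{r_*}(\tau)$ are allowed to be non-monotone and to have critical points, neutral modes or embedded eigenvalues.
\end{remark}

The choice $r_*=0$ gives a statement with no spectral hypothesis.

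\begin{corollary}[Optimal exponents]\label{cor}
There are $c_{00},\nu_0>0$, depending only on $m$, such that for $\nu\le\nu_0$ and $c_0\le c_{00}$ the conditions
\[
\norm{u_{in}}_{H^N}\le c_0^{1/2}\nu^{2/3},\qquad\norm{\bar u_{in}}_{H^N}\le c_0\nu
\]
imply (i)--(iii) and $\sup_t\norm{u(t)}_{L^2\cap L^\infty}\lesssim c_0+\nu^{1/4}$. Neither exponent can be lowered. Indeed, there are fixed smooth fields $w$ and $w'$, with $w_0=0$ and $w'_{\neq}=0$, such that the data $\nu^{2/3}w$ and $\nu w'$ each give $\liminf_{\nu\to0}\sup_t\norm{u(t)}_2>0$.
\end{corollary}

One might expect spectral stability to fail once the streak is large, and its failure to mark the onset of transition. Both expectations are wrong for \eqref{NS}.

\begin{theorem}\label{thm:ex}
\begin{itemize}
\item[(a)] For every $A$ there is a spectrally stable $r_*\in H^\infty$ with $\norm{S_{r_*}(1)}_\infty\ge A$ and $\norm{\partial_zS_{r_*}(1)}_\infty\ge A$.
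\item[(b)] There is a nonempty $H^m$-open set $\mathcal O$ of rolls, none of which is spectrally stable, with the following property. For every $K$ and all $\nu\le\nu_0(m,K)$, every $u_{in}$ satisfying \eqref{size} and $r[u_{in}]\in\mathcal O$ gives a global solution obeying (i)--(iii).
\end{itemize}
\end{theorem}

\begin{remark}
Our $N$ is finite but very large, so Theorem \ref{thm:main} does not contain the $H^2$ result of \cite{WZ}. Our conclusions are in Sobolev norms, whereas those of \cite{BGM1} are in Gevrey norms. Optimality in Corollary \ref{cor} means a departure of order one from the Couette flow, not turbulence. We do not determine the amplitude at which streak breakdown actually occurs.
\end{remark}

\subsection{Discussion of Theorem \ref{thm:main}}
The proof has two main ideas. At early times we use a norm which follows the Orr mechanism only within a time $L\ll\nu^{-1/3}$ of each critical time. This makes the echoes small for any $K$. At late times we use the fact that the streak is small and analytic during an initial time of order $\nu^{-1}$. During that time the waves decay at a rate independent of $\nu$, down to size $e^{-c/\nu}$. While the streak is large it then suffices to bound their growth by $e^{\vartheta t}$ with $\vartheta$ small, and this follows from the absence of growing modes alone.

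Several tools come from earlier work. The bounded weight in \S\ref{sec:high} is a ghost weight in the sense of Alinhac \cite{Al}. Its rate is essentially that of the multiplier $w_L$ in \cite{BGM1}, summed over neighboring streamwise frequencies as in the 2D work \cite{WZ2}. The weight in \S\ref{sec:linear} combines an escape function, as in \cite{FS}, with a Fourier version of the complex deformation used for viscosity limits in \cite{GZ,JW}. Theorem \ref{thm:ex}(b) is analogous to delayed loss of stability in slow--fast ODEs \cite{Ne}. The long-wave dispersion relation in its proof is of the kind found in \cite{Ho,BCY}.

\subsection{Notations and conventions}
Superscripts on vectors denote components, and $\jap a=(1+|a|^2)^{1/2}$. Each copy of $\Torus$ has total measure one, and $\Pi$ is the average in $z$. We set
\[
\mu=\nu^{1/3},\qquad T=\mu t,\qquad T_1=(40m|\log\nu|)^{1/3},\qquad t_1=T_1/\mu,
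\]
so that $e^{-T_1^3/8}=\nu^{5m}$. Unless stated otherwise, constants may depend on $m,K,r_*$, and $\nu$ is small in terms of these. We use the standard fact that \eqref{NS} has a unique local $H^N$ solution, which continues as long as its $H^3$ norm stays bounded.

\section{Outline of the proof}

\subsection{Weakly nonlinear heuristics and design of the norm}
We first give the motivation, which is not used in the proofs. By \eqref{ab}, the component $\alpha$ can create a component $\beta$ larger by a factor $\rho/|k|$ as it passes the critical time $t=\eta/k$. The natural linear norm is thus $(\rho/|k|)|\alpha|+|\beta|$. A mode at its critical time meets a wave with gradient $\epsilon t$ and excites a mode with $\rho\approx t$. The gain in this norm is $\epsilon t^2$, which is of order $K$ at $t\approx\mu^{-1}$. Capping the weight at $L$ reduces the gain to $\epsilon tL$, at the price of a linear growth rate $1/L$.

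Accordingly, for a small constant $\theta$ fixed in \S\ref{sec:high}, we define
\begin{equation}\label{norm}
L=\min(1+t,\theta/\mu),\qquad g=\min(\rho/|k|,L),\qquad |W|_\xi^2=g^2|\mathbf a\cdot W|^2+|\mathbf b\cdot W|^2,\qquad d=\frac{|k|h}{\rho^2}
\end{equation}
for $W\in\mathbb C^3$. If $k=0$ we set $g=L$ and $d=0$. If $h=0$ we set $|W|_\xi=|(W^1,W^3)|$. Since $1\le g\le L$,
\begin{equation}\label{normprop}
|W|_\xi\le L|W|\ \text{ for all }W,\qquad |W|\le|W|_\xi\ \text{ and }\ |W^2|\le(d+L^{-1})|W|_\xi\ \text{ for }W\perp\xi_t.
\end{equation}

\subsection{Main estimates}

\begin{proposition}[Early times]\label{prop:early}
Assume \eqref{size}. Then the solution exists on $[0,t_1]$ and satisfies
\begin{gather*}
\norm{U_{\neq}}_{H^m}\lesssim\epsilon e^{-T^3/8},\qquad\jap t^2\norm{U^2_{\neq}}_{H^m}\lesssim\epsilon(1+T)^3e^{-T^3/8},\\
\norm{\bar u}_{H^m}\lesssim\nu,\qquad\norm{u_0^1}_{H^m}\lesssim\mu^2(1+T),\qquad\norm{\nu^{-1}\bar u(t_1)-r[u_{in}]}_{H^m}\lesssim\nu^{1/4}.
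\end{gather*}
\end{proposition}

\begin{proposition}[Late times]\label{prop:late}
Under the hypotheses of Theorem \ref{thm:main} the solution is global. The pair $Y(\tau)=(u_0^1,\nu^{-1}\bar u)(\tau/\nu)$ tends to zero in $H^m$, and for $t\ge t_1$,
\[
\norm{(Y-Y_r)(\nu t)}_{H^m}\lesssim\nu^{1/4},\qquad\norm{u_{\neq}(t)}_{H^m}\le\epsilon\nu^{2m}e^{-\mu(t-t_1)/2-\phi(t)},
\]
where $\phi\ge0$, and $\phi(t)\ge c/\nu$ for $t\ge1/\nu$.
\end{proposition}

These are proved in \S\S\ref{sec:high}--\ref{sec:low} and \S\S\ref{sec:linear}--\ref{sec:late} respectively. Theorem \ref{thm:ex} is proved in \S\ref{sec:ex}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Parts (i) and (ii) follow from the two propositions and Lemma \ref{lem:streak}. For $t\le t_1$ we use that $\norm{S_r(\nu t)}_{H^m}\lesssim\nu t$. Part (iii) for $t\le t_1$ is contained in Proposition \ref{prop:early}. For $t\ge t_1$ it follows from Proposition \ref{prop:late}, because $\norm{U_{\neq}}_{H^m}\lesssim\jap t^m\norm{u_{\neq}}_{H^m}$, $e^{T_1/2}\le\nu^{-1}$ and $\jap t^{m+2}e^{-\mu t/4}\lesssim\nu^{-(m+2)/3}$.
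\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The roll $r_*=0$ is spectrally stable by \eqref{couette} below. By \eqref{eff} we have $\norm{r}_{H^m}\lesssim c_0$, and hence $\sup_\tau\norm{Y_r}_{H^m}\lesssim c_0$ by Lemma \ref{lem:streak}. Theorem \ref{thm:main} gives the first assertion.

Now fix $0\ne\chi\in C_c^\infty(\Real)$, small enough for the first assertion to apply below, and take the oblique waves $w=\chi(y)(\sin x\sin z,\,0,\,\cos x\cos z)$. Since $w^2=0$, the roll $r=r[\nu^{2/3}w]$ is a fixed nonzero multiple of $\PP(0,\chi(y)^2\sin2z)$. Its curl depends on $z$, so its component $r^2$ is not zero. Hence $S_r\not\equiv0$, and (i) gives the lower bound. The field $w'=(0,r)$ has $r[\nu w']=r$, so the same argument applies to it.
\end{proof}

\section{Estimates on the streak system}
We need \eqref{streak} with a force $H=(H_S,H_R)$, meaning that $\dv H_S$ and $\PP\dv H_R$ are added to the two right-hand sides.

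\begin{lemma}\label{lem:streak}
Let $m\ge2$. Let $Y=(S,R)$ solve the forced system on $[\tau',\tau'')$, with $\norm{Y(\tau')}_{H^m}+\norm H_{L^2H^m}\le B$. The following hold with constants depending only on $m$ and $B$.
\begin{itemize}
\item[(a)] $\norm Y_{L^\infty H^m}+\norm{\grad Y}_{L^2H^m}\lesssim1$. For two such solutions,
\[
\norm{Y-Y'}_{L^\infty H^m}\lesssim\norm{(Y-Y')(\tau')}_{H^m}+\norm{H-H'}_{L^2H^m}.
\]
\item[(b)] If $\tau''=\infty$, then $Y(\tau)\to0$ in $H^m$.
\item[(c)] If $H=0$, then for $0\le\tau-\tau'\le\tau_B$, where $\tau_B=\tau_B(m,B)>0$,
\[
\norm{e^{(\tau-\tau')|\partial_y|}R(\tau)}_{H^m}\lesssim1,\qquad\norm{e^{(\tau-\tau')|\partial_y|}S(\tau)}_{H^m}\lesssim\norm{S(\tau')}_{H^m}+\tau-\tau'.
\]
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $\norm\cdot$ and $(\cdot,\cdot)$ refer to $H^m$. Since $R\in L^2$ is divergence-free, $\Pi R^2=0$. The Poincar\'e inequality in $z$ gives
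\begin{equation}\label{liftup}
|(R^2,S)|\le\norm{\grad R}\norm{\grad S}\le\tfrac12\norm{\grad Y}^2.
\end{equation}
We also have
\begin{equation}\label{tri}
|(R\cdot\grad f,f)|\lesssim\norm{\grad R}\norm{\grad f}\norm f,\qquad
|(R\cdot\grad f,f')|\lesssim\norm{\grad f}\big(\norm{\grad R}\norm{f'}+\norm R\norm{\grad f'}\big).
\end{equation}
In the first, the terms with no derivative on $R$ vanish. For the second, write $R=(1-\Pi)R+(0,\Pi R^3)$ and note that $(\Pi R^3)\partial_zf$ has zero $z$-average. When $f=R$, the embedding $H^1\subset L^4$ and interpolation improve the first bound to $\norm{\grad R}_{H^1}\norm{\grad R}\norm R$.

The 2D energy and enstrophy inequalities bound $\grad R$ in $L^2H^1$. Gr\"onwall's inequality, applied in turn to
\[
\tfrac d{d\tau}\norm R^2+\norm{\grad R}^2\lesssim\norm{\grad R}_{H^1}^2\norm R^2+\norm H^2,\qquad
\tfrac d{d\tau}\norm S^2+\norm{\grad S}^2\lesssim\norm{\grad R}^2(1+\norm S^2)+\norm H^2,
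\]
gives the first part of (a). By \eqref{liftup} and \eqref{tri},
\[
\tfrac d{d\tau}\norm{Y-Y'}^2\lesssim\big(\norm{\grad Y}^2+\norm{\grad Y'}^2\big)\norm{Y-Y'}^2+\norm{H-H'}^2,
\]
which gives the second part.

For (b), write $R\cdot\grad f=\partial_y(R^2f)+\partial_z(R^3f-\Pi R^3\,\Pi f)$ and $R^2=\partial_z\partial_z^{-1}R^2$. By (a), $Y$ then solves a heat equation whose source is $\dv\widetilde H$ with $\widetilde H\in L^2H^m$. Hence $\limsup_{\tau\to\infty}\norm{Y(\tau)}\lesssim\norm{\widetilde H}_{L^2(\tilde\tau,\infty;H^m)}$ for every $\tilde\tau$, and (b) follows.

Part (c) is the argument of Foias and Temam \cite{FT}. Let $\tilde R,\tilde S$ be the weighted unknowns, with $|\partial_y|$ first replaced by $\min(|\partial_y|,n)$. The weight is submultiplicative, so
\[
\tfrac d{d\tau}\norm{\tilde R}\lesssim(1+\norm{\tilde R})^2\norm{\tilde R},\qquad
\tfrac d{d\tau}\norm{\tilde S}\lesssim(1+\norm{\tilde R})^2\norm{\tilde S}+\norm{\tilde R}.
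\]
Integrate for a short time and let $n\to\infty$.
\end{proof}

\section{High norm estimate}\label{sec:high}
Let $s=m+3$ and $N=s+3000(5m+2)$. In this section and the next we work on an interval $[0,t^\star]\subset[0,t_1]$ on which the following bootstrap hypotheses hold:
\begin{equation}\label{boot}
\norm{U_{\neq}}_{H^s}\le4K_1\epsilon e^{-T^3/8},\qquad\norm{\bar u}_{H^s}\le4K_2\nu,\qquad\norm{u_0^1}_{H^s}\le4K_3\mu^2(1+T).
\end{equation}
The constants $K_1=K_1(m)\ge1$ and $K_2,K_3\ge K$ are chosen in \S\ref{sec:low}.

We begin with a pointwise bound on the nonlinearity. Let $\xi=\xi'+\xi''$ and $n=\jap{\xi''}$. A prime on $\rho,h,g,d,\mathbf a,\mathbf b$ means evaluation at $\xi'$.

\begin{lemma}\label{lem:symbol}
Let $W\perp\xi'_t$ and $F\perp\xi''_t$. Put $\mathcal B=(W\cdot\xi''_t)F+(F\cdot\xi'_t)W$ and $\bar F=(F^2,F^3)$. With absolute constants,
\begin{align}
|\mathcal B|_\xi&\lesssim n^2|F|\big(Ltd'+\jap t+\rho+\rho'\big)|W|_{\xi'}&&\text{if }k''\ne0,\label{sym1}\\
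|\mathcal B|_\xi&\lesssim n\big(|F|(L+|k|)+|\bar F|L\rho'\big)|W|_{\xi'}&&\text{if }k''=0.\label{sym2}
\end{align}
\end{lemma}

\begin{proof}
We have $W\cdot\xi_t''=W\cdot\xi''-tk''W^2$. By \eqref{normprop}, the first term of $\mathcal B$ contributes at most
\[
n|F|\big(L+\mathbf 1_{k''\neq0}(Ltd'+t)\big)|W|_{\xi'},
\]
which is acceptable in both cases because $L\le1+t$.

For the second term we claim that
\begin{equation}\label{transfer}
|W|_\xi\lesssim\Big(1+\frac g{g'}+\frac{nL}{\jap{h'}}\Big)|W|_{\xi'}.
\end{equation}
This is immediate if $h=0$ or $h'=0$. Otherwise expand $W$ in the basis $\mathbf a',\mathbf b'$ and use
\[
|\mathbf a\cdot\mathbf b'|=\frac{|\eta_t|\,|lk'-kl'|}{h\rho h'}=\frac{|\eta_t|\,|kl''-lk''|}{h\rho h'}\le\frac n{h'}.
\]

Suppose $k''\ne0$. Since $tk''F^2=\xi''\cdot F$, we have $|F^2|\lesssim n|F|/\jap t$. Therefore
\[
|F\cdot\xi'_t|\lesssim n|F|\big(h'+\rho'/\jap t\big)\lesssim n|F|\rho'.
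\]
For the last term of \eqref{transfer} we use $(h'+\rho'/\jap t)L/\jap{h'}\lesssim\jap t+\rho'$. For the middle term, either $g'=L$ and $g/g'\le1$, or else $\rho'g/g'=g|k'|\le\rho+nL$. This proves \eqref{sym1}.

Suppose $k''=0$. Then $k'=k$ and $g/g'\lesssim n$. Also $|F\cdot\xi'_t|\le|F||k|+|\bar F|\rho'$ and $|k|\le h'$. Now \eqref{transfer} gives \eqref{sym2}.
\end{proof}

\begin{lemma}\label{lem:high}
Under \eqref{boot}, $\norm{U(t)}_{H^N}\le\nu^{-2}\epsilon$.
\end{lemma}

\begin{proof}
Where $g=\rho/|k|$, the ratio $g/\rho$ is constant in time. Where $g=L$, its logarithmic derivative is at most $\dot L/L+|k|/\rho\le2/L$. Thus \eqref{ab} and \eqref{normprop} give
\begin{equation}\label{modewise}
\tfrac12\partial_t|\widehat U|_\xi^2\le\big(-\nu\rho^2+d+3/L\big)|\widehat U|_\xi^2+|\widehat U|_\xi|\widehat\cN|_\xi.
\end{equation}
This also holds for $h=0$, where $\widehat U^2=0$. Define
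\[
D(t,\xi)=\sum_{j\in\mathbb Z}\jap j^{-2}d(t,k+j,\eta,l),\qquad Z=e^{-2\int_0^tD}\jap\xi^N|\widehat U|_\xi.
\]
Since $\int_0^\infty d\,dt\le\pi$, the exponential factor is bounded above and below by absolute constants. We have $d\le D$. Moreover $d'\lesssim n^3d(t,k',\eta,l)\lesssim n^5D(t,\xi)$, and so
\begin{equation}\label{dD}
d'\lesssim n^{5/2}D(t,\xi)^{1/2}D(t,\xi')^{1/2}.
\end{equation}

After symmetrization, $\widehat\cN(\xi)$ is a constant times the integral of $\mathcal B$ over $|\xi''|\le|\xi'|$, with $W=\widehat U(\xi')$ and $F=\widehat U(\xi'')$. In this region $\jap\xi^N\lesssim\jap{\xi'}^N$. We apply Lemma \ref{lem:symbol}, \eqref{dD} and Young's inequality. The factor $n^5|F|$ is placed in $L^1$, which is controlled by the $H^7$ norms and hence by \eqref{boot}. This gives
\begin{align*}
\tfrac12\tfrac d{dt}\norm Z_2^2&+\nu\norm{\rho Z}_2^2+\norm{D^{1/2}Z}_2^2-\tfrac3L\norm Z_2^2\\
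&\lesssim\mu^2e^{-T^3/8}\Big(Lt\norm{D^{1/2}Z}_2^2+\jap t\norm Z_2^2+\norm{\rho Z}_2\norm Z_2\Big)\\
&\quad+\mu^2(1+T)\Big(L\norm Z_2^2+\norm{|k|^{1/2}Z}_2^2\Big)+\nu L\norm{\rho Z}_2\norm Z_2,
\end{align*}
with a constant independent of $\theta$.

We have $\mu^2Lte^{-T^3/8}\lesssim\theta$, so we may fix $\theta\le1$ such that the first term is absorbed on the left. The two terms containing $\norm{\rho Z}_2\norm Z_2$ have coefficients $O(\mu^2)$, so they are at most $\frac\nu4\norm{\rho Z}_2^2+C\mu\norm Z_2^2$. Next, $D\ge k^2/\rho^2$ implies $|k|\le\nu^{-1/2}(\nu\rho^2+D)$. Since $\mu^2(1+T_1)\nu^{-1/2}\to0$, the term with $|k|^{1/2}$ is also absorbed. What remains is
\[
\tfrac d{dt}\norm Z_2\le\Big(\frac3{1+t}+C\mu(1+T)\Big)\norm Z_2.
\]
As $L(0)=1$, we obtain $\norm U_{H^N}\lesssim\norm Z_2\lesssim(1+t_1)^3e^{C(1+T_1)^2}\epsilon$. This is at most $\nu^{-2}\epsilon$ because $T_1^2=o(|\log\nu|)$.
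\end{proof}

\section{Low norm estimates}\label{sec:low}
We now improve \eqref{boot} and prove Proposition \ref{prop:early}. Each right-hand side in \eqref{boot} is at least $\epsilon\nu^{5m}$. By interpolation with Lemma \ref{lem:high} and the choice of $N$,
\begin{equation}\label{interp}
\text{the bounds \eqref{boot} hold in }H^{s+10}\text{ with an extra factor }C\mu^{-1/100}.
\end{equation}

\subsection{Non-zero frequencies}
Let $U^{lin}$ be the solution of the linearized equation with data $(u_{in})_{\neq}$. By Lemma \ref{lem:high} and \eqref{lin}, the parts of $U$ and $U^{lin}$ with $|\eta|>\mu^{-1/2}$ have $H^{s+3}$ norm at most $\epsilon\nu^{5m+2}$. They are negligible in every estimate of this subsection. For $|\eta|\le\mu^{-1/2}$ and $k\ne0$, the inequality $\rho^2\ge t^2/2-\eta^2$ gives
\begin{equation}\label{kelvin}
e^{-\nu\int_{t'}^t\rho^2}\lesssim e^{-\nu(t^3-t'^3)/8},\qquad0\le t'\le t\le t_1.
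\end{equation}
Incompressibility gives $t\norm{U^2_{\neq}}_{H^j}\lesssim\norm{U_{\neq}}_{H^{j+1}}$. Since $U\cdot\grad_L=U\cdot\grad-tU^2\partial_X$, it follows for $j\ge2$ that
\begin{equation}\label{Nest}
\norm{\cN_{\neq}}_{H^j}\lesssim\big(\norm U_{H^{j+1}}+t\norm{\bar u}_{H^{j+1}}\big)\norm{U_{\neq}}_{H^{j+1}}.
\end{equation}
By \eqref{interp}, $\norm{\cN_{\neq}}_{H^{s+9}}\lesssim\mu^{2-1/50}(1+T)\epsilon e^{-T^3/8}$. Duhamel's formula with \eqref{lin} and \eqref{kelvin} now yields
\begin{equation}\label{close}
\norm{U_{\neq}-U^{lin}}_{H^{s+3}}\le\mu^{9/10}\epsilon e^{-T^3/8},\qquad\norm{U_{\neq}}_{H^{s+3}}\le2K_1\epsilon e^{-T^3/8},
\end{equation}
where $K_1$ is determined by the bound on $U^{lin}$ alone.

\subsection{Zero frequencies}
Let $v=(U^2_{\neq},U^3_{\neq})$. Then
\begin{equation}\label{zero}
(\partial_t-\nu\Delta)\bar u=-\PP\dv\big(\bar u\otimes\bar u+(v\otimes v)_0\big),\qquad
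(\partial_t-\nu\Delta)u_0^1=-u_0^2-\dv\big(\bar uu_0^1+(vU^1_{\neq})_0\big).
\end{equation}
By \eqref{close}, the time integrals of the wave terms are at most $C_mK^2\nu$ in $H^{s+2}$. By \eqref{interp}, the time integrals of the two quadratic terms in $u_0$ are $o(\nu)$ in $H^{s+2}$. Choosing $K_2$ and then $K_3$ large in terms of $m$ and $K$, we get
\begin{equation}\label{zeroimp}
\norm{\bar u}_{H^{s+2}}\le2K_2\nu,\qquad\norm{u_0^1}_{H^{s+2}}\le2K_3\mu^2(1+T).
\end{equation}
Together with \eqref{close}, this improves \eqref{boot}. By continuity the solution exists, and all these bounds hold, on $[0,t_1]$.

\subsection{Inviscid damping}
By \eqref{Nest}, \eqref{close} and \eqref{zeroimp}, $\norm{\cN_{\neq}}_{H^{s+1}}\lesssim\mu^2(1+T)\epsilon e^{-T^3/8}$. By \eqref{ab}, the function $Q=\rho^2\widehat U^2_{\neq}$ satisfies
\[
|(\partial_t+\nu\rho^2)Q|\lesssim|\xi|^2\jap t|\widehat\cN_{\neq}|,\qquad\jap t^2|\widehat U^2_{\neq}|\lesssim|\xi|^2|Q|.
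\]
The frequencies $|\eta|>\mu^{-1/2}$ are again negligible. For the others we use \eqref{kelvin}, and we obtain
\[
\jap t^2\norm{U^2_{\neq}}_{H^{s-3}}\lesssim\big(1+\mu^2\jap t^2(1+T)\big)\epsilon e^{-T^3/8}\lesssim\epsilon(1+T)^3e^{-T^3/8}.
\]

\subsection{The effective roll}
Let $v_\infty=(0,\sum_{k\ne0}e^{-\nu k^2t^3/3}u^3_{\infty,k}e^{ikX})$. We have $|\nu\int_0^t\rho^2-\nu k^2t^3/3|\lesssim\nu\jap t^2|\xi|^2$. The explicit linear solution and \eqref{close} therefore give
\[
\norm{v-v_\infty}_{H^{m+1}}\lesssim\epsilon\big(\jap t^{-2}+\nu\jap t^2+\mu^{9/10}e^{-T^3/8}\big).
\]
Since $v$ and $v_\infty$ are $O(\epsilon)$ in $H^{m+1}$, it follows that
\[
\Big\lVert\int_0^{t_1}(v\otimes v)_0\,dt-\int_0^\infty(v_\infty\otimes v_\infty)_0\,dt\Big\rVert_{H^{m+1}}\lesssim\epsilon^2\big(1+T_1^3+\mu^{-1/10}\big)\lesssim\nu^{13/10}.
\]
Integrate the first equation of \eqref{zero} over $[0,t_1]$. The terms $\nu\Delta\bar u$ and $\bar u\otimes\bar u$ contribute $O(\nu^2t_1)$ in $H^m$. Finally $\int_0^\infty e^{-2\nu k^2t^3/3}dt=(3/(2\nu k^2))^{1/3}\Gamma(4/3)$. Hence $\bar u(t_1)=\nu r[u_{in}]+O(\nu^{13/10})$ in $H^m$, which completes the proof of Proposition \ref{prop:early}.

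\section{Linear estimates near a streak}\label{sec:linear}
Fix $k\ne0$. In this section functions depend on $(y,z)$, we write $\Delta_k=\Delta-k^2$, and $\norm\cdot$ is the $L^2$ norm or the corresponding operator norm. Linearize the Navier--Stokes equations at $(y+S,\nu R)(t,y,z)$ and solve for the pressure. The last two components $v$ of the $k$-th mode satisfy the closed system
\begin{equation}\label{veq}
\partial_tv=\cA_k(S)v+\nu\Delta_kv-\nu\mathcal Ev,
\end{equation}
where $V=y+S$ and, with sums over $i,j\in\{2,3\}$,
\[
\cA_k(S)=-ikV+\cK,\qquad\cK v=2ik\grad\Delta_k^{-1}(\grad V\cdot v),\qquad\mathcal Ev=R\cdot\grad v+v\cdot\grad R-2\grad\Delta_k^{-1}(\partial_iR^j\partial_jv^i).
\]
The domain of $\cA_k$ is $\{v\in L^2:yv\in L^2\}$. Let $\cS_k(t,t')$ be the solution operator of \eqref{veq}. We have $\norm\cK\le\norm{\grad V}_\infty$. So if $\norm{(S,R)}_{H^{30}}\le B$, the energy estimate gives
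\begin{equation}\label{crude}
\norm{v(t)}^2+\nu\int_{t'}^t\norm{\grad v}^2\le e^{2C_B(t-t')}\norm{v(t')}^2,
\end{equation}
with $C_B$ independent of $k$ and $\nu$.

For $k>0$, the relations $p=-2ik\Delta_k^{-1}(\grad V\cdot v)$ and $ik(V-c)v=-\grad p$ match the solutions of \eqref{Ray} with the eigenfunctions of $\cA_k$ for the eigenvalue $-ikc$. Negative $k$ follows by conjugation. Thus $S$ is Rayleigh unstable exactly when some $\cA_k(S)$ has an eigenvalue with positive real part.

When $S=0$, the symbol of $\cK$ is at most $2\jap{\eta/k}^{-1}$. Since $|\int_\sigma^{\sigma'}\jap a^{-1}da|\le2\log(1+|\sigma-\sigma'|)$, integration along $\eta-kt$ gives
\begin{equation}\label{couette}
\norm{e^{t\cA_k(0)}}\le(1+t)^4.
\end{equation}

\subsection{A weighted inequality}
For $\gamma,\lambda\ge0$ and $\nu\in(0,1]$, write $\sigma=\eta/k$ and define
\[
f(\sigma)=\frac{\gamma\jap\sigma^{-1}+\lambda}{1+\nu\sigma^2},\qquad M(\eta)=\exp\int_0^{\eta/k}f,\qquad
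\Omega(\zeta)=(1+|\zeta|)^{2\gamma}e^{\lambda\min(|\zeta/k|,\,\pi\nu^{-1/2})}.
\]
With an absolute constant,
\begin{equation}\label{slow}
f(\sigma)\lesssim\jap{\sigma-\sigma'}^3f(\sigma'),\qquad M(\eta)\le\Omega(\eta-\eta')M(\eta').
\end{equation}
We regard $f,M,\jap\sigma$ as Fourier multipliers and put $[F]=\sum_l\int\jap\zeta^3\Omega(\zeta)|\widehat F(\zeta,l)|\,d\zeta$.

\begin{lemma}\label{lem:weight}
There is an absolute constant $C_0$ such that
\[
\re(M\cA_k(S)v,Mv)_{L^2}\le-\big(1-C_0[\partial_yS]\big)\norm{f^{1/2}Mv}^2+\big(2+C_0[\grad S]\big)\norm{\jap\sigma^{-1/2}Mv}^2.
\]
\end{lemma}

\begin{proof}
On the Fourier side $-iky$ acts as $k\partial_\eta$, and integration by parts gives the contribution $-\norm{f^{1/2}Mv}^2$. Since $S$ is real, $-ikS$ contributes only through its commutator with $M$. With $\zeta=\eta-\eta'$, the mean value theorem and \eqref{slow} give
\[
|k|\,|M(\eta)-M(\eta')|\lesssim|\zeta|\jap\zeta^3\Omega(\zeta)f(\sigma)^{1/2}f(\sigma')^{1/2}M(\eta').
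\]
By Young's inequality this contribution is at most $C_0[\partial_yS]\norm{f^{1/2}Mv}^2$. Finally, the symbol of $2ik\grad\Delta_k^{-1}$ is at most $2\jap\sigma^{-1}$. Write $\grad V=(1,0)+\grad S$. For the part $\grad S$, use \eqref{slow} and $\jap\sigma^{-1/2}\lesssim\jap\zeta^{1/2}\jap{\sigma'}^{-1/2}$.
\end{proof}

\subsection{Small streaks}

\begin{lemma}\label{lem:small}
There is an absolute $c_1>0$ with the following property. Let $0\le\delta\le1$ and $0\le\lambda\le\delta|k|$, and set $J=\exp\min(\delta|\partial_y|,\pi\lambda\nu^{-1/2})$. Suppose that $\norm{JS}_{H^{30}}\le c_1$ and $\norm{JR}_{H^{30}}\le B$ on $[t',t]$, and that $\nu\le\nu_0(B)$. Then
\[
\norm{\cS_k(t,t')}\le C\nu^{-12}\exp\big(\pi\lambda\nu^{-1/2}-(\mu+\lambda/4)(t-t')\big),
\]
with $C$ absolute. In particular $J=1$ when $\lambda=0$.
\end{lemma}

\begin{proof}
Take $\gamma=12$. By Cauchy--Schwarz, $[\grad S]\lesssim c_1$ and $[R]+[\grad R]\lesssim B$. By \eqref{slow},
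\[
|(M\mathcal Ev,Mv)_{L^2}|\le\tfrac12\norm{(-\Delta_k)^{1/2}Mv}^2+CB^2\norm{Mv}^2.
\]
The symbol of $-\Delta_k$ is at least $k^2\jap\sigma^2$. For $c_1$ small, Lemma \ref{lem:weight} therefore gives
\[
\tfrac12\tfrac d{dt}\norm{Mv}^2\le-\sum_l\int\Big(\tfrac34f+\tfrac12\nu k^2\jap\sigma^2-\frac3{\jap\sigma}-C\nu B^2\Big)|M\widehat v|^2d\eta.
\]
If $\nu\sigma^2\le1$, the first three terms in the bracket sum to at least $\jap\sigma^{-1}+\frac12\nu\jap\sigma^2+\frac\lambda4\ge\frac32\mu+\frac\lambda4$. If $\nu\sigma^2>1$, they sum to at least $\frac12k^2-3\nu^{1/2}\ge\frac14-3\nu^{1/2}+\frac\lambda4$. So the bracket is at least $\mu+\lambda/4$ for small $\nu$. To finish, note that $\sup M/\inf M=\exp\int_\Real f\le C\nu^{-12}e^{\pi\lambda\nu^{-1/2}}$.
\end{proof}

\subsection{Large streaks}

\begin{lemma}\label{lem:large}
Rayleigh instability is an open condition on $S\in H^{30}$. Suppose that $S_*\in H^{30}$ is not Rayleigh unstable, and fix $k\ne0$, $\vartheta>0$ and $B$. Then there are $\delta,\nu_0,C>0$ such that
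\[
\norm{\cS_k(t,t')}\le Ce^{\vartheta(t-t')}
\]
whenever $\nu\le\nu_0$, and $\norm{S-S_*}_{H^{30}}\le\delta$ and $\norm R_{H^{30}}\le B$ on $[t',t]$.
\end{lemma}

\begin{proof}
\emph{The spectrum.} The operators $\cK$ and $\cK^*$ map $L^2$ to $H^1$. For $\re\omega>0$, the function $(\omega+ikV)^{-1}$ is bounded and vanishes at infinity, so $(\omega+ikV)^{-1}\cK$ is compact. By the analytic Fredholm theorem, the spectrum of $\cA_k(S)$ in $\re\omega>0$ consists of isolated eigenvalues. Their Riesz projections depend continuously on bounded perturbations, which proves the first assertion.

\emph{The inviscid semigroup.} Let $\cA=\cA_k(S_*)$. Its resolvent exists in $\re\omega>0$, and we claim that it is uniformly bounded in $\re\omega\ge\vartheta/2$. This is clear for large $\re\omega$ and on compact sets, so it remains to consider $|\im\omega|\to\infty$. If $(\omega-\cA)v=F$, then $\norm{(\omega+iky)v}\lesssim\norm F+\norm v$. As $S_*$ and $\grad S_*$ vanish at infinity,
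\[
\norm{(\cA-\cA_k(0))v}\lesssim\sup_{y,z}\frac{|S_*|+|\grad S_*|}{|\omega+iky|}\,\big(\norm F+\norm v\big)=o(1)\big(\norm F+\norm v\big).
\]
By \eqref{couette}, the resolvent of $\cA_k(0)$ is uniformly bounded in this half-plane. Hence $\norm v\lesssim\norm F$, as claimed. The Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN} says that a strongly continuous semigroup on a Hilbert space is $O(e^{\omega_0t})$ if the resolvent of its generator is uniformly bounded in $\re\omega>\omega_0$. So we can fix $t_0$ with
\[
\norm{e^{t_0\cA}}+2\le e^{\vartheta t_0}.
\]

\emph{The viscous problem.} Let $v$ solve \eqref{veq} on $[t',t'+t_0]$ with $\norm{v(t')}=1$, and let $I_n=e^{\Delta/n^2}$. The operators $[I_n,V]$, $(1-I_n)\cK$ and $\cK(1-I_n)$ have norm $O(1/n)$. By \eqref{crude}, $v$ is bounded and $\nu\mathcal Ev=O(\nu^{1/2})$ in $L^1_tL^2$. Therefore
\[
(\partial_t-\cA)I_nv\qquad\text{and}\qquad(\partial_t+ikV-\nu\Delta_k)(1-I_n)v
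\]
are both $O(n^{-1}+\delta+\nu n^2+\nu^{1/2})$ in $L^1_tL^2$. The evolution associated with the second operator is a contraction. Choosing $n$ large and then $\delta,\nu_0$ small, we get $\norm{v(t'+t_0)}\le\norm{e^{t_0\cA}}+2\le e^{\vartheta t_0}$. Iterate this, and use \eqref{crude} on the last partial interval.
\end{proof}

\section{Enhanced dissipation at late times}\label{sec:late}
We now prove Proposition \ref{prop:late}. We may assume $\epsilon>0$.

\subsection{Bootstrap constants}
Write $Y_*=(S_*,R_*)=Y_{r_*}$ and $B=1+\sup_\tau\norm{Y_*}_{H^m}$. Let $\tau_0\le1/3$ be small depending only on $m$ and $B$, as specified below. By Lemma \ref{lem:streak}(b), there is $\tau_1>1$ with $\norm{S_*(\tau)}_{H^m}\le c_1/2$ for $\tau\ge\tau_1$. Put $\vartheta=\tau_0^2/(16\tau_1)$ and choose an integer $k_0\ge\max(1,C_B/\vartheta)$. Then $\delta_0$ is chosen small, and $\nu_0$ is chosen last.

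Define $\phi$ by $\phi(t_1)=0$ and
\[
\phi'=\tau_0/4\ \text{ for }2\tau_0<\nu t<3\tau_0,\qquad\phi'=-2\vartheta\ \text{ for }3\tau_0<\nu t<\tau_1,\qquad\phi'=0\ \text{ otherwise}.
\]
Then $\phi\ge0$, and $\phi\ge\tau_0^2/(8\nu)$ for $\nu t\ge3\tau_0$. Set
\[
\kappa(k)=\min(|k|,k_0),\qquad\psi(t,k)=\tfrac\mu2(t-t_1)+\kappa(k)\phi(t),\qquad E(t)=\norm{e^\psi u_{\neq}(t)}_{H^m}.
\]
Since $\psi$ is nonnegative and subadditive in $k$, the weighted $H^m$ norm satisfies the usual product estimate. Proposition \ref{prop:early} gives $E(t_1)\lesssim\jap{t_1}^m\epsilon\nu^{5m}$, so $E(t_1)\le\epsilon\nu^{4m}$. We assume that
\begin{equation}\label{boot2}
E(t)\le\epsilon\nu^{2m}\quad\text{on }[t_1,t^\star]
\end{equation}
and improve this by a factor $2$. All times below lie in this interval.

\subsection{Zero frequencies}
By \eqref{zero}, $Y=(S,R)$ solves the forced streak system with $\norm H_{H^m}\lesssim\nu^{-2}\norm{u_{\neq}}_{H^m}^2$. By \eqref{boot2},
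\begin{equation}\label{force}
\norm H_{L^2H^m}\le\nu,\qquad\norm H_{L^2(\tau\ge\tau_0;H^m)}\le e^{-\tau_0\nu^{-2/3}/2}.
\end{equation}
By \eqref{size}, $r$ is bounded in $H^{m+2}$. So $Y_r$ is bounded in $H^{m+2}$, and $Y_r(\nu t_1)=(0,r)+O(\nu t_1)$ in $H^m$. Proposition \ref{prop:early} and Lemma \ref{lem:streak}(a) now give
\begin{equation}\label{track}
\sup_\tau\norm{Y-Y_r}_{H^m}\lesssim\nu^{1/4},\qquad\sup_\tau\norm{Y-Y_*}_{H^m}\le C(m,B)\delta_0.
\end{equation}
In particular $\norm Y_{H^m}\le B$.

\subsection{The linear propagator}
We claim that for the coefficients $Y$, all $k\ne0$ and $t_1\le t'\le t$,
\begin{equation}\label{prop}
\norm{\cS_k(t,t')}\lesssim\nu^{-12}\exp\Big(\tfrac\mu4(t-t_1)-\mu(t-t')-\kappa(k)\big(\phi(t)-\phi(t')\big)\Big).
\end{equation}
We first consider $t',t$ within each of four ranges of slow time.

On $[\nu t_1,2\tau_0]$ we have $\norm S_{H^m}\le C(m,B)(\tau_0+\delta_0)\le c_1$, by Lemma \ref{lem:streak}(c) and \eqref{track}. On $[\tau_1,\infty)$ we also have $\norm S_{H^m}\le c_1$. In both ranges, Lemma \ref{lem:small} with $\lambda=0$ gives the bound $C\nu^{-12}e^{-\mu(t-t')}$.

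On $[2\tau_0,3\tau_0]$ we apply Lemma \ref{lem:small} with $\delta=\tau_0$ and $\lambda=\tau_0\kappa(k)$. To check its hypothesis, let $Y'=(S',R')$ be the unforced solution with $Y'(\tau_0)=Y(\tau_0)$. For $\tau_0$ and $\delta_0$ small, Lemma \ref{lem:streak}(c) gives on this range
\[
\norm{JR'}_{H^m}\le C(m,B),\qquad\norm{JS'}_{H^m}\le C(m,B)(\tau_0+\delta_0)\le c_1/2.
\]
By \eqref{force} and Lemma \ref{lem:streak}(a),
\[
\norm{J(Y-Y')}_{H^m}\lesssim\exp\big(\pi k_0\nu^{-1/2}-\tau_0\nu^{-2/3}/2\big)\longrightarrow0.
\]
We obtain the bound $e^{C\nu^{-1/2}}e^{-(\mu+\tau_0\kappa(k)/4)(t-t')}$.

On $[3\tau_0,\tau_1]$ and for $|k|\le k_0$, apply Lemma \ref{lem:large} at each $S_*(\tau)$, and let $\delta(\tau)$ be the smallest of the resulting radii. By compactness, the range splits into finitely many intervals, on each of which $S_*$ stays within $\delta(\tau)/2$ of one $S_*(\tau)$. For $\delta_0$ small, \eqref{track} lets us use the lemma on each interval, giving the bound $Ce^{\vartheta(t-t')}$. For $|k|>k_0$, \eqref{crude} gives $e^{\vartheta k_0(t-t')}$. Both are at most $Ce^{(2\vartheta\kappa(k)-\mu)(t-t')}$.

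Multiplying these bounds proves \eqref{prop}. Indeed, a loss beyond $C\nu^{-12}$ occurs only when $\nu t\ge2\tau_0$, and it is then at most $e^{C\nu^{-1/2}}\le e^{\mu(t-t_1)/4}$.

\subsection{Non-zero frequencies}
Each mode of $v=(u^2_{\neq},u^3_{\neq})$ solves \eqref{veq} with a source given by the Leray projection of $-u_{\neq}\cdot\grad u_{\neq}$. By subadditivity of $\kappa$, we have $\norm{e^{\kappa\phi}(u_{\neq}\cdot\grad u_{\neq})}_2\lesssim e^{-\mu(t-t_1)}E^2$. Duhamel's formula and \eqref{prop} give
\begin{equation}\label{vL2}
\norm{e^\psi v(t)}_2\lesssim\nu^{-12}e^{-\mu(t-t_1)/4}\big(E(t_1)+(t-t_1)\sup E^2\big)\lesssim\epsilon\nu^{4m-13}.
\end{equation}

It remains to recover derivatives. Let $\tilde u=e^\psi u_{\neq}$. We have $|\partial_t\psi|\lesssim1$, and the commutators with $y\partial_x$ are bounded on $H^m$. Writing the quadratic terms in divergence form, the $H^m$ energy estimate gives
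\[
\tfrac d{dt}E^2+\nu\norm{\grad\tilde u}_{H^m}^2\le C\nu^{-1}E^2.
\]
Incompressibility gives $\norm{\tilde u}_{H^{-1}}\lesssim\norm{e^\psi v}_2$. Splitting frequencies at a large multiple of $\nu^{-1}$, we find
\[
(C\nu^{-1}+1)E^2\le\nu\norm{\grad\tilde u}_{H^m}^2+C'\nu^{-2m-3}\norm{e^\psi v}_2^2.
\]
Hence $\frac d{dt}E^2+E^2\lesssim\nu^{-2m-3}\norm{e^\psi v}_2^2$. By \eqref{vL2}, $E\lesssim\epsilon\nu^{3m-15}$, which improves \eqref{boot2} since $m\ge30$.

So the solution is global, and \eqref{boot2}--\eqref{track} hold for all $t\ge t_1$. Lemma \ref{lem:streak}(b) gives $Y\to0$. This proves Proposition \ref{prop:late}.

\section{Large stable streaks and unstable streaks}\label{sec:ex}

\subsection{Proof of Theorem \ref{thm:ex}(a)}
Let $A>0$, and fix $\chi\in C_c^\infty(\Real)$ with $\chi(0)=1$. For large $\ell$ let
\[
r=3A\big(\chi(y/\ell)\cos z,\ -\ell^{-1}\chi'(y/\ell)\sin z\big),\qquad Y^a=(S^a,R^a)=e^{-\tau}(-\tau r^2,\,r).
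\]
The pair $Y^a$ solves \eqref{streak} up to the terms $\partial_y^2Y^a$ and $R^a\cdot\grad Y^a$. These are $O(\ell^{-1/2}e^{-\tau/2})$ in every $H^j$, while $Y^a=O(e^{-\tau/2})$ in every $W^{j,\infty}$. By \eqref{liftup} and \eqref{tri}, the difference $Y'=Y_r-Y^a$ obeys
\[
\tfrac d{d\tau}\norm{Y'}_{H^j}^2+\norm{\grad Y'}_{H^j}^2\lesssim\norm{Y'}_{H^j}\norm{\grad Y'}_{H^j}^2+e^{-\tau/2}\big(\norm{Y'}_{H^j}^2+\ell^{-1}\big).
\]
By continuity, $\sup_\tau\norm{Y'}_{H^j}\lesssim\ell^{-1/2}$ for each $j\ge2$ and large $\ell$. Since $3/e>1$, this gives the two lower bounds at $\tau=1$.

Now take $\lambda=0$ in the definition of $[\,\cdot\,]$. The Fourier transform of $\chi(y/\ell)$ concentrates at $\zeta=0$. So for each fixed $\gamma$, as $\ell\to\infty$,
\[
\sup_\tau[\partial_yS_r]\to0,\qquad\limsup_{\ell\to\infty}\ \sup_\tau[\grad S_r]\le C_\chi A,
\]
with $C_\chi$ independent of $\gamma$. Choose $\gamma=4(3+C_0C_\chi A)$ and then $\ell$ large. If $\cA_k(S_r(\tau))v=\omega v$ with $v\ne0$, Lemma \ref{lem:weight} gives
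\[
\re\omega\,\norm{Mv}_2^2\le\sum_l\int\Big(\frac\gamma{4\jap\sigma}-\frac f2\Big)|M\widehat v|^2d\eta\le\gamma\nu^{1/2}\norm{Mv}_2^2.
\]
Here $\nu\in(0,1]$ is just a free parameter in the weight. Letting it tend to zero shows that $\re\omega\le0$, so $r$ is spectrally stable.\qed

\subsection{Proof of Theorem \ref{thm:ex}(b)}

\begin{lemma}\label{lem:unst}
Some divergence-free $r\in H^\infty$ is not spectrally stable.
\end{lemma}

Assume this for the moment. By Lemmas \ref{lem:streak}(a) and \ref{lem:large}, the set $\mathcal U$ of rolls which are not spectrally stable is open in $H^m$. It is nonempty and does not contain $0$. It therefore has a boundary point $r_*$, and $r_*$ is spectrally stable. Let $\delta_0$ be given by Theorem \ref{thm:main}. Then $\mathcal O=\{r\in\mathcal U:\norm{r-r_*}_{H^m}<\delta_0\}$ has the required properties.

\begin{proof}[Proof of Lemma \ref{lem:unst}]
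We show that a small streak is unstable to long waves, and then rescale. Fix a divergence-free $r_1\in H^\infty$ whose component $r_1^2$ is not zero. For small $b$ and $\tau\le1$, we have $Y_{br_1}=b(S_1,R_1)+O(b^2)$ in $H^m$, where $R_1=e^{\tau\Delta}r_1$ and $S_1=-\tau R_1^2$. Let $S=S_{br_1}(1)$ and $V=y+S$. Since $\Pi S_1=0$, we have $\norm{\Pi S}_2=O(b^2)$. All estimates below are locally uniform in $\im c>0$.

\emph{Step 1: the dispersion function.} Let $\Phi(y)=(y-c)^{-2}$ and
\[
\Lambda(c)=\int\big(\Phi(V)-\Phi(y)\big)\,dy\,dz=\int\Big(\Phi'(y)S+\tfrac12\Phi''(y)|S|^2\Big)dy\,dz+O(b^3).
\]
Averaging \eqref{streak} in $z$ gives $\Pi S=\partial_yI$, where $(\partial_\tau-\partial_y^2)I=-\Pi(R^2S)$ and $I(0)=0$. Let $I_1$ be defined in the same way from $(S_1,R_1)$. Integrating by parts, we get $\Lambda=b^2\Lambda_2+O(b^3)$, where
\[
\Lambda_2(c)=6\int\frac{q(y)}{(y-c)^4}\,dy,\qquad q=\big(\tfrac12\Pi|S_1|^2-I_1\big)\big|_{\tau=1}\in L^1(\Real).
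\]
The energy identity for $S_1$ gives $\int q\,dy=-\int_0^1\norm{\grad S_1}_2^2\,d\tau<0$. By dominated convergence, $c^4\Lambda_2(c)\to6\int q$ as $c\to\infty$ in the sector $\pi/8\le\arg c\le3\pi/8$. On a large arc in this sector, the argument of $\Lambda_2$ thus passes from near $\pi/2$ to near $-\pi/2$. Hence $\Lambda_2$ is not constant, and $\Lambda_2(c_0)>0$ for some $c_0$ with $\im c_0>0$.

\emph{Step 2: reduction to a scalar equation.} Consider \eqref{Ray} with $k$ replaced by a small real $a>0$. It is equivalent to $\dv((V-c)^{-2}\grad p)=a^2(V-c)^{-2}p$. Put
\[
\varphi_0=\frac1{y-c},\qquad D_\pm=\pm\partial_y+\varphi_0,\qquad G=(D_+,\partial_z,a)^T,\qquad G'=(D_-,-\partial_z,a),\qquad\mathsf e=\frac{(y-c)^2}{(V-c)^2}-1.
\]
For $p=(y-c)\varphi$ we have $G\varphi=\varphi_0(\grad p,ap)$, and the equation becomes $G'(1+\mathsf e)G\varphi=0$. Since $\mathsf e=-2\varphi_0S+O(|S|^2)$,
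\[
\norm{\mathsf e}_{L^1\cap L^\infty}=O(b),\qquad\norm{\Pi\mathsf e}_1=O(b^2).
\]

Let $\mathcal H=G'G$ and $\mathcal R=(a^2-\Delta)^{-1}$. The identity $D_+D_-=-\partial_y^2$ gives
\[
\mathcal H^{-1}=(a^2-\partial_z^2)^{-1}(1-D_-\mathcal RD_+),\qquad D_+\mathcal H^{-1}=\mathcal RD_+,\qquad\mathcal H^{-1}D_-=D_-\mathcal R.
\]
So the matrix operator $\cT=G\mathcal H^{-1}G'$ is explicit. On functions with zero $z$-average it is bounded on $L^2$ uniformly in $a$, and $\cT_{33}=O(a^2)$. On $z$-independent functions, $\mathcal R$ has kernel $e^{-a|y-y'|}/(2a)$. There the entries with an index $2$ vanish, and $\cT_{11}=-\partial_y^2\mathcal R$ has norm at most one on $L^2$. The entries $\cT_{13}=a\mathcal RD_+$ and $\cT_{31}=aD_-\mathcal R$ have uniformly bounded kernels. The entry $\cT_{33}=1-D_-\mathcal RD_+$ has kernel
\[
\frac a2e^{-a|y-y'|}-\frac{\varphi_0(y)\varphi_0(y')}{2a}\big(1+a|y-y'|\big)e^{-a|y-y'|}=-\frac{\varphi_0(y)\varphi_0(y')}{2a}+O(1).
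\]
Both the formula and the bound use $(y-y')\varphi_0(y)\varphi_0(y')=\varphi_0(y')-\varphi_0(y)$.

Let $Z_0=(0,0,\varphi_0)^T$. We have shown that
\[
\cT W=-\frac1{2a}Z_0\int Z_0\cdot W+\cT'W,
\]
where $\cT':L^1\cap L^2\to L^2+L^\infty$ is bounded uniformly in $a$. Thus $\mathsf e\cT'$ has norm $O(b)$ on $L^1\cap L^2$, and we may set $W=(1+\mathsf e\cT')^{-1}(\mathsf eZ_0)$. The function $\Theta(c)=\int Z_0\cdot W$ is holomorphic, and
\[
\Theta(c)=\int\mathsf e\varphi_0^2-\int\mathsf e\varphi_0\,\cT'_{33}(\mathsf e\varphi_0)+O(b^3)=\Lambda(c)+O(b^3+a^2b^2).
\]

Suppose that $\Theta(c)=2a$. Then $W\ne0$ and $W=-\mathsf e\cT W$. The function $\varphi=-\mathcal H^{-1}G'W$ has $G\varphi=-\cT W\in L^2$ and $\mathsf eG\varphi=W$. Hence $\varphi\ne0$ and $G'(1+\mathsf e)G\varphi=0$. The corresponding $p$ is tempered, and $(\Delta-a^2)p=2\grad V\cdot\grad p/(V-c)\in L^2$. So $p\in H^2$ is a growing mode with wavenumber $a$.

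\emph{Step 3: a root, and rescaling.} Take $a=1/n$ with $n$ an integer, and $b^2=2a/\Lambda_2(c_0)$. As $n\to\infty$,
\[
b^{-2}\big(\Theta(c)-2a\big)\longrightarrow\Lambda_2(c)-\Lambda_2(c_0)
\]
uniformly near $c_0$. By Hurwitz's theorem, $\Theta(c)=2a$ has a root with $\im c>0$ for large $n$. Finally let $r(y,z)=nb\,r_1(ny,nz)$. By the scaling of \eqref{streak}, $S_r(n^{-2},y,z)=n^{-1}S(ny,nz)$. For this streak, $p(ny,nz)$ solves \eqref{Ray} with $k=1$ and wave speed $c/n$.
\end{proof}

\end{document}
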